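# Localisations of simply connected spaces need not be simply connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a negative answer to Dror Farjoun's question whether every homotopical localisation of a simply connected space is simply connected. For every finite perfect group $\pi$ we construct a space $Y$ with fundamental group $\pi$ that is a localisation of its own $n$-connected cover, for every $n\ge 1$.

## 1. Introduction

Let $f$ be a map of spaces. A space $T$ is *$f$-local* if $\operatorname{map}(f,T)$ is a weak equivalence. A map $g$ is an *$f$-equivalence* if $\operatorname{map}(g,T)$ is a weak equivalence for every $f$-local $T$. Every space $S$ has an essentially unique $f$-equivalence $S\to L_fS$ to an $f$-local space [DF].

We call a map $\eta:S\to Y$ *a localisation* if
$$\eta^*:\operatorname{map}(Y,Y)\longrightarrow \operatorname{map}(S,Y)$$
is a weak equivalence. In that case $L_\eta S\simeq Y$.

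Localisation and completion at sets of primes preserve simply connected spaces and nilpotent spaces [BK, Bo], as well as virtually nilpotent spaces [DDK]. Ronan's theory of nilpotent $G$-spaces [Ro] is built on these facts. Dror Farjoun's work in the 1990s raised the problem of which such properties follow from idempotence alone. The most basic case is the following (see [DF, Ta, Ca]).

**Question.** If $S$ is simply connected, is $L_fS$ simply connected for every $f$?

### Previously known results

* The answer is yes for the classical localisations above. By van Kampen's theorem it is also yes when $f$ is a $\pi_1$-surjective map of connected spaces, which covers nullifications.
* Higher connectivity can drop. Neisendorfer [Ne] found a localisation that recovers the $p$-completion of a 2-connected finite complex from any of its connected covers. The result is still simply connected.
* Rodríguez, Scherer and Viruel [RSV] showed that localisations of groups need not preserve perfectness.
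* Ivanov and Kadantsev [IK] recently answered Farjoun's companion question for groups by constructing a non-nilpotent localisation of a finite $p$-group. Classifying spaces then give a non-nilpotent localisation of a nilpotent aspherical space.

These group-theoretic counterexamples all start from a nontrivial fundamental group. To my knowledge the Question has remained open. For example, simple connectivity of a localised sphere is a separate hypothesis in the main theorems of [St].

### New results

Write $Y\langle n\rangle$ for the $n$-connected cover of $Y$, so that $Y\langle1\rangle$ is the universal cover.

**Theorem.** *For every finite perfect group $\pi$ there is a connected space $Y$ such that:*

1. *$\pi_1Y\cong\pi$, and $\pi_iY$ is a finite 2-group for each $i\ge2$;*
2. *$Y\langle n\rangle\to Y$ is a localisation for every $n\geq1$.*

So the answer to the Question is no, and no connectivity hypothesis repairs it. The class of virtually nilpotent spaces does not contain all the resulting localisations either.

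**Corollary.** *Let $\pi\neq1$, and let $f$ be the disjoint union of the maps $Y\langle n\rangle\to Y$. Then $L_f(Y\langle n\rangle)\simeq Y$ for all $n\ge1$. Moreover, there are simply connected spaces $S$ for which $\pi_1L_fS$ has arbitrarily large cardinality and is not virtually solvable.*

*Proof.* The space $Y$ is $f$-local and each $Y\langle n\rangle\to Y$ is an $f$-equivalence. This gives the first claim.

For an infinite set $I$, put $S=\bigvee_I Y\langle1\rangle$. The map $S\to\bigvee_IY$ is an $f$-equivalence and $Y^I$ is $f$-local. Hence $\bigvee_IY\to Y^I$ factors through $L_fS$. Thus $\pi_1L_fS$ has a quotient containing $\bigoplus_I\pi$. ∎

### The idea

We construct an extension of finite groups $1\to G\to E\to\pi\to1$, and obtain $Y$ from $BE$ by completing the fibre $BG$ at 2. Completion makes the fibre simply connected. By the Sullivan conjecture, maps into it are still governed by group theory.

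We arrange that every map $B\pi\to Y$ is null. We also arrange that every map $BG\to Y$ either comes from an automorphism of $E$, or factors through a quotient $R$ of $G$ for which the corresponding quotient of $E$ is $R\times\pi$. In both cases the map extends uniquely over $BE$.

The use of distinguished subspaces in Section 3 adapts a classical device of Brenner and Corner [Co]. Gluing a rigid group to another group along its centre, as in Section 4, also occurs in [IK].

## 2. Maps between classifying spaces

Mapping spaces are derived and unbased. The subscript $0$ denotes the component of the constant maps. We write $BH^\wedge$ for the Bousfield–Kan 2-completion, $c_g$ for conjugation by $g$, and $\Phi$ for the Frattini subgroup. A finite group is *2-perfect* if it has no quotient of order 2. Equivalently, it is generated by elements of odd order.

We use the following known results, in which $H$ and $J$ are finite groups.

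**(F1)** [BK, II.5, VII.4–5]. The map $BH\to BH^\wedge$ is a mod 2 homology equivalence, and it is a weak equivalence if $H$ is a 2-group. The functor $\operatorname{map}(-,BH^\wedge)$ inverts mod 2 homology equivalences. The homotopy groups of $BH^\wedge$ are finite 2-groups, and $\pi_1$ is the largest 2-group quotient of $H$. If $H_0\lhd H$ and $H/H_0$ is a 2-group, then $BH_0^\wedge\to BH^\wedge\to B(H/H_0)$ is a fibre sequence.

**(F2)** [BLO, Prop. 2.1], resting on work of Miller, Lannes, Dwyer–Zabrodsky and Mislin. For a finite 2-group $P$, the set $[BP,BH^\wedge]$ is the set of conjugacy classes of homomorphisms $\rho:P\to H$. The natural map
$$BC_H(\rho P)^\wedge\to\operatorname{map}(BP,BH^\wedge)_\rho$$
is an equivalence.

We say that $\rho$ *represents* the corresponding map. Suppose that $P\le J$ and that $\rho$ represents the restriction of a map $BJ\to BH^\wedge$. Inner automorphisms of $J$ induce maps homotopic to the identity of $BJ$. Therefore:
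$$\text{if } Q\le P \text{ and } g\in N_J(Q), \text{ there is } x\in H \text{ with } \rho c_g=c_x\rho \text{ on } Q. \tag{1}$$

**(F3)** (Zabrodsky's lemma.) Let $F\to S\to S'$ be a fibre sequence of connected spaces, and suppose that $T\to\operatorname{map}(F,T)_0$ is an equivalence. Then $\operatorname{map}(S',T)\to\operatorname{map}(S,T)$ is an equivalence onto the components of maps that are null on $F$. This follows by writing $\operatorname{map}(S,T)$ as the homotopy limit over $s\in S'$ of $\operatorname{map}(F_s,T)$.

**(F4)** (Puig's hyperfocal subgroup theorem [Pu].) If $J$ is 2-perfect with Sylow 2-subgroup $P$, then $P$ is generated by the subgroups $[Q,g]$, where $Q\le P$ and $g\in N_J(Q)$ has odd order.

The next two lemmas are standard consequences.

**Lemma 2.1.** *Let $P$ be a Sylow 2-subgroup of $J$. The constant maps give an equivalence from $BH^\wedge$ to the space of all maps $BJ\to BH^\wedge$ that are null on $BP$.*

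*Proof.* Consider the simplicial $J$-set $T_n=(J/P)^{n+1}$. Its realisation $T$ is $P$-equivariantly contractible, because $P$ fixes a vertex. Hence $T_{hJ}\simeq BJ$ and $T/P\simeq *$. By transfer, $T/J$ is mod 2 acyclic.

The space in question is the homotopy limit over $n$ of the spaces of componentwise null maps $(T_n)_{hJ}\to BH^\wedge$. Each $(T_n)_{hJ}$ is a disjoint union of classifying spaces of 2-groups, indexed by $T_n/J$. By (F2), the homotopy limit is $\operatorname{map}(T/J,BH^\wedge)\simeq BH^\wedge$. ∎

**Lemma 2.2.** *If $J$ is 2-perfect and $\gcd(|J|,|H|)$ is a power of 2, then $BH^\wedge\to\operatorname{map}(BJ,BH^\wedge)$ is an equivalence.*

*Proof.* Let $\rho$ represent the restriction of a map to a Sylow 2-subgroup. In (1), take $g$ of odd order. The order of $c_x$ on $\rho(Q)$ divides both $|H|$ and the order of $g$, so it is 1. Thus $\rho$ kills $[Q,g]$. By (F4), $\rho$ is trivial. Now apply Lemma 2.1. ∎

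## 3. A rigid 2-group

Let $\tau$ be an endomorphism of a group $W$. A homomorphism $\rho$ between groups with $W$-action is *$\tau$-equivariant* if $\rho(w\cdot u)=\tau(w)\cdot\rho(u)$.

A *cover* of a 2-group $U$ with $W$-action is an equivariant surjection $\widetilde U\to U$ of finite 2-groups such that $\widetilde U=[\widetilde U,W]$ and $W$ fixes the kernel pointwise.

**Proposition 3.1.** *Let $\Pi$ be a finite group and $Z$ a nonzero cyclic $\mathbb F_2\Pi$-module. There are a cyclic group $W$ of order prime to $2|\Pi|$ and a finite 2-group $U$ with an action of $W\times\Pi$, with the following properties.*

* *(a) $U=[U,W]$. The subgroup $\Phi(U)$ is central and has an invariant decomposition $Z\oplus M'$, and $C_U(W)=Z$.*
* *(b) $V=U/\Phi(U)$ is a free $\mathbb F_2\Pi$-module on which $W\times\Pi$ acts faithfully.*
* *(c) Every cover $\widetilde U\to U$ induces an isomorphism of Frattini quotients. For every $\tau$, every $\tau$-equivariant homomorphism $\rho:\widetilde U\to U$ is trivial or surjective.*
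* *(d) If $\rho:U\to U$ is $\tau$-equivariant and surjective, then $\tau$ is an automorphism. Moreover $\rho=g\theta$, where $g\in\Pi$ and $\theta$ is an automorphism that commutes with $\Pi$ and fixes $Z$ pointwise.*

*Proof.* **The field.** Put $\mathcal J=\Pi\sqcup\{0,\infty,*\}$ and $b=3^{|\mathcal J|}$. List the proper divisors of $b$ as $d_j$, for $j\in\mathcal J$. Choose a power $\ell>1$ of 2 that is congruent to 1 modulo the odd part of $|\Pi|$.

Let $\mathbb F$ be the field with $\ell^{2b}$ elements. Let $W\le\mathbb F^\times$ be the subgroup of order $\ell^b+1$, which is prime to $2|\Pi|$. Write
$$\sigma_j(\lambda)=\lambda^{\ell^{d_j}},\qquad \bar\lambda=\lambda^{\ell^b}.$$

A subgroup of $\mathbb F^\times$ with more than $\ell^b$ elements spans $\mathbb F$ additively, because its span is a subfield. This applies to $W$. It also applies to $\{\lambda\sigma_j(\lambda):\lambda\ne0\}$, whose order is
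$$(\ell^{2b}-1)/(\ell^{d_j}+1)\ge3(\ell^b-1).$$

**The group.** Let $V=\mathbb F\Pi\oplus\mathbb F\Pi$, with $W$ acting by scalars and $\Pi$ by left multiplication. Let $I=\Pi\sqcup\Pi$ be its standard basis. Subscripts on vectors denote coordinates. Define surjections $V\to\mathbb F\Pi$ by
$$l_0(x,y)=y,\qquad l_\infty(x,y)=x,\qquad l_s(x,y)=xs+y\quad(s\in\Pi).$$

Put $M_j=\mathbb F\Pi$ for $j\ne *$. Let $M_*$ be the $\mathbb F$-vector space on the ordered pairs of distinct elements of $I$. The group $\Pi$ permutes the basis of each $M_j$. We let $w\in W$ act on $M_j$ by the scalar $w\sigma_j(w)$, and trivially on $Z$.

Choose a generator $z_0$ of $Z$. Choose $\kappa\in\mathbb F$ with $\operatorname{Tr}\kappa=1$, where $\operatorname{Tr}$ is the trace to $\mathbb F_2$. For $v=(x,y)$ and $v'=(x',y')$, define
$$
\begin{aligned}
\beta_j(v,v')&=\sum_{g\in\Pi} l_j(v)_g\,\sigma_j\big(l_j(v')_g\big)\,g\ \in M_j\qquad(j\ne *),\\
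\beta_*(v,v')&=\big(v_i\,\sigma_*(v'_{i'})\big)_{i\ne i'}\ \in M_*,\\
\beta_Z(v,v')&=\sum_{g\in\Pi}\operatorname{Tr}\big(\kappa\, x_g\overline{x'_g}\big)\,gz_0\ \in Z.
\end{aligned}
$$
Put $M'=\bigoplus_jM_j$ and $M=Z\oplus M'$. These maps are the components of a biadditive, $(W\times\Pi)$-equivariant map $\beta:V\times V\to M$. Let $U=V\times M$, with the diagonal action and the multiplication
$$(v,m)(v',m')=(v+v',\,m+m'+\beta(v,v')).$$
The subgroup $M$ is central. The square of $(v,m)$ is $q(v):=\beta(v,v)$. Write $q_j$ and $q_Z$ for the components of $q$.

The stabiliser in $W$ of any nonzero vector of $V$, $M_j$ or $Z$ has order $1$, $\ell^{d_j}+1$ or $\ell^b+1$ respectively. These orders are all different. The modules are semisimple over $\mathbb F_2W$, so we obtain:

**(†)** *If $\tau\in\operatorname{Aut}W$, there is no nonzero $\tau$-equivariant additive map between two different members of the list $V$, $Z$, $M_j$ $(j\in\mathcal J)$.*

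**Proof of (a) and (b).** The group $\Phi(U)$ is generated by squares, so it is a $W$-submodule of $M$. By (†) it is the sum of its projections to the summands. We check that each projection is onto.

* For $Z$, we have $q_Z(g,0)=gz_0$.
* For $j\ne*$, the values of $q_j$ include all $\lambda\sigma_j(\lambda)g$. These span $M_j$.
* The span of the values of $q_*$ is an $\mathbb F$-subspace, since $q_*(\lambda v)=\lambda\sigma_*(\lambda)q_*(v)$. The vector $q_*(\lambda i+i')$ has entries $\lambda$ and $\sigma_*(\lambda)$ at $(i,i')$ and $(i',i)$, and zeros elsewhere. As $\sigma_*\ne1$, these vectors span $M_*$.

So $\Phi(U)=M$. Every $w\neq1$ satisfies $[V,w]=V$, and hence $[U,w]=U$. The rest of (a) and (b) is clear from the construction.

**Proof of (c).** The Frattini quotient of $\widetilde U$ is a semisimple $W$-module with zero coinvariants, so it has no nonzero fixed vectors. Hence the kernel of the cover lies in $\Phi(\widetilde U)$, and the Frattini quotient is $V$. In particular $[\widetilde U,w]=\widetilde U$ for every $w\neq1$.

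Suppose that $\rho$ is nontrivial. Then $\tau$ kills no $w\ne1$, so $\tau$ is an automorphism. Let $\alpha:V\to V$ be the map induced by $\rho$. If $\alpha$ were zero, $\rho$ would factor through a nonzero $\tau$-equivariant map $V\to M$, contrary to (†). So $\alpha\ne0$.

If a sum $\sum w_i$ of elements of $W$ vanishes in $\mathbb F$, then $(\sum\tau(w_i))\alpha=0$, and so $\sum\tau(w_i)=0$. Therefore $\tau$ extends to a field automorphism of $\mathbb F$, and $\alpha$ is $\tau$-semilinear.

Consider the composite $\Phi(\widetilde U)\xrightarrow{\rho}M\to M_j$. It kills the kernel of the cover, because $M_j^W=0$. By (†) it then factors through an additive map $\gamma_j:M_j\to M_j$. Since $\rho$ preserves squares, $q_j\alpha=\gamma_jq_j$. Thus $\alpha$ maps the zero set of $q_j$ into itself.

For $j\ne*$, this zero set is $\ker l_j$. Taking $j=0$, $j=\infty$ and $j=1\in\Pi$ gives $\alpha=\alpha_0\oplus\alpha_0$. Taking $j=s$ gives $\alpha_0(xs)=\alpha_0(x)s$. Hence $\alpha_0(x)=\alpha_0(1)\tau(x)$, where $\tau$ acts on coordinates.

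The zero set of $q_*$ consists of the vectors with at most one nonzero coordinate. So $\alpha_0(1)=ag$ for some $a\in\mathbb F^\times$ and $g\in\Pi$. That is,
$$\alpha(v)=ag\,\tau(v). \tag{2}$$
In particular $\alpha$ is onto, and therefore so is $\rho$.

**Proof of (d).** Apply the preceding argument with $\widetilde U=U$, and put $\theta=g^{-1}\rho$ with $g$ as in (2). For $h\in\Pi$, the automorphism $\theta^{-1}h^{-1}\theta h$ is $W$-equivariant and induces the identity on $V$. It differs from the identity by an equivariant homomorphism $V\to M$, which vanishes by (†). So $\theta$ commutes with $\Pi$.

By (†), $\theta$ also preserves each summand of $M$. Hence
$$\theta(hz_0)=\theta(q_Z(h,0))=q_Z(ah,0)\in\{0,hz_0\}.$$
Since $\theta$ is injective, it fixes every $hz_0$, and so fixes $Z$ pointwise. ∎

## 4. The extension $G\to E\to\pi$

Fix a finite perfect group $\pi$, which we may assume nontrivial. By the Feit–Thompson theorem it has no nontrivial quotient of odd order. It is therefore generated by its Sylow 2-subgroups. Let $2^e$ be their order.

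### 4.1. An extension to which 2-subgroups cannot be lifted

**Lemma 4.1.** *There is an extension $1\to A\to\hat\pi\to\pi\to1$, with $A$ finite abelian and $2^eA=0$, in which every solution of $x^{2^e}=1$ lies in $A$.*

*Proof.* For each subgroup $J\le\pi$ of order 2, Shapiro's lemma gives
$$H^2(\pi;\operatorname{Coind}_J^\pi\mathbb Z/2^e)\cong H^2(J;\mathbb Z/2^e).$$
So there is an extension of $\pi$ by this coinduced module in which the preimage of $J$ maps to $\mathbb Z/2^{e+1}$ over $J$. In it, every lift of the generator of $J$ has order divisible by $2^{e+1}$.

Let $\hat\pi$ be the fibre product of these extensions over $\pi$. If $x^{2^e}=1$ and $x\notin A$, some power of $x$ lifts an involution of $\pi$. This is impossible. ∎

### 4.2. The groups $R$, $N$ and $\Pi$

Choose a prime $k>|\pi|$. Every prime divisor of $2^k-1$ is congruent to 1 modulo $k$, so $2^k-1$ is prime to $|\pi|$. Let $\zeta$ be a primitive $(2^k-1)$-th root of unity. Put $\mu=\langle\zeta\rangle$ and $\mathcal O=\mathbb Z_2[\zeta]$, the unramified extension of the 2-adic integers of degree $k$. Define the affine groups
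$$\Gamma_j=(\mathcal O/2^j)\rtimes\mu\qquad(j\ge1).$$
The group $\Gamma_1$ acts on the set $\Omega=\mathcal O/2$. Put
$$\Lambda=(\mathcal O/2^e)^\Omega,\qquad R=\Gamma_e^{\,\Omega}\rtimes\Gamma_1=\Lambda\rtimes(\mu^\Omega\rtimes\Gamma_1).$$

The first two integral homology groups of $\mathcal O/2^j$ are the group itself and its exterior square. Modulo 2, the eigenvalues of $\zeta$ on them are $\zeta^{2^a}$ and $\zeta^{2^a+2^{a'}}$, where $0\le a,a'<k$ and $a\ne a'$. None equals 1, since $k\ge3$. So the $\mu$-coinvariants vanish, and $H^i(\Gamma_j;\mathbb F_2)=0$ for $i=1,2$. The Künneth theorem and the Hochschild–Serre spectral sequence give
$$H^1(R;\mathbb F_2)=H^2(R;\mathbb F_2)=0. \tag{3}$$

Let $D$ be the additive group of affine maps $\Lambda\to A$, that is, sums of a constant and a homomorphism. Identify $A$ with the constants. The affine action of $R$ on $\Lambda$ and the action of $\hat\pi$ on $A$ give commuting actions on $D$.

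Let $t\in\Gamma_1\le R$ be translation by 1. It is an involution acting freely on $\Omega$. Let $R_1$ be its normal closure in $R$. We claim that
$$[D,R_1]=D. \tag{4}$$
Choose $x\in\mu^\Omega$ taking the two values $\zeta$ and $1$ on each $t$-orbit. All coordinates of $y=[x,t]\in R_1$ are $\zeta^{\pm1}$. So $y-1$ is invertible on $\Lambda$ and on $D/A=\operatorname{Hom}(\Lambda,A)$. In particular $\Lambda\le R_1$. Also $[D,\Lambda]=A$, since $\Lambda$ is free over $\mathbb Z/2^e$. This proves (4).

Now define
$$N=D\rtimes R,\qquad \Pi=\big(D\rtimes(R\times\hat\pi)\big)\big/\{(a,1,a^{-1}):a\in A\}.$$
The subgroup factored out is normal: $A\le\hat\pi$ acts trivially on $D$, the group $R$ fixes the constants, and $\hat\pi$ acts in the same way on both copies of $A$. We have
$$N\lhd\Pi,\qquad \Pi/N=\pi,\qquad \Pi/D=R\times\pi.$$
The kernel of $\Pi\to R$ is $D\hat\pi$. The formula $(d,x)\mapsto d(0)x$ defines a homomorphism
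$$\ker(\Pi\to R)\longrightarrow\hat\pi\quad\text{over }\pi. \tag{5}$$

Finally, put $\widehat\Pi=\Pi\times_{\Gamma_1}\Gamma_2$. This is an extension of $\Pi$ by $Z=2\mathcal O/4\mathcal O$. The group $\Pi$ acts on $Z$ through $\Pi\to\Gamma_1\to\mu$. Thus $Z$ is a simple $\mathbb F_2\Pi$-module, $Z^N=0$, and $R_1$ acts trivially on $Z$.

### 4.3. The groups $K$, $G$ and $E$

Apply Proposition 3.1 to $\Pi$ and $Z$. Let $\widehat\Pi$ act on $U$ through $\Pi$, and set
$$E=\big(U\rtimes(W\times\widehat\Pi)\big)\big/\{(z,1,z^{-1}):z\in Z\}.$$
The subgroup factored out is normal by Proposition 3.1(a). The groups $K=U\rtimes W$ and $\widehat\Pi$ embed in $E$ and intersect in $Z$. Both $U$ and $K$ are normal, with
$$E/U=W\times\Pi,\qquad E/K=\Pi.$$
Let $G$ be the preimage of $N$ in $E$. Then $K\le G\lhd E$ and $E/G=\pi$.

**Lemma 4.2.**

* *(a) $K$, $N$ and $G$ are 2-perfect, and $\gcd(|G|,|\pi|)$ is a power of 2. Hence all homomorphisms from $K$, $N$ or $G$ to $\pi$ are trivial.*
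* *(b) $C_E(U)\le U$ and $C_E(K)=Z$. The centre of $G$ is trivial.*
* *(c) Every element of $E$ of order dividing $|W|$ is $K$-conjugate to an element of $W$.*
* *(d) Some normal 2-subgroup $O$ of $G$ contains every involution of $G$.*

*Proof.* (a) Use $U=[U,W]$, equations (3) and (4), and the choices of $k$ and $W$.

(b) The group $E/U$ acts faithfully on $V$, so $C_E(U)\le U$. Proposition 3.1(a) then gives $C_E(K)=Z$. The centre of $G$ lies in $Z^N=0$.

(c) Such an element lies in $K$, because $|W|$ is prime to $|\Pi|$. Apply Hall's theorem to the solvable group $K$.

(d) Let $x\in G$ be an involution. Its image in $W$ is trivial, so $x\in U\widehat\Pi$. The group $U\widehat\Pi/M'$ is an extension of $V\rtimes\Pi$ by $Z$, in which the preimage of $\Pi$ is $\widehat\Pi$. Write the image of $x$ in $V\rtimes\Pi$ as $vs$. We claim that $s$ maps trivially to $\Gamma_1$.

Suppose $s\ne1$. Since $V$ is free over $\mathbb F_2\langle s\rangle$, the involution $vs$ is conjugate to $s$ by an element of $V$. So $s$ lifts to an involution of $\widehat\Pi$. Every element of $\Gamma_2$ with square 1 lies in $2\mathcal O/4\mathcal O$, which proves the claim.

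Let $O$ be the preimage of $D\rtimes\Lambda\le E/U$. It is a normal 2-subgroup of $G$, and it has odd index in $\ker(G\to\Gamma_1)$. Hence it contains $x$. ∎

For $H\in\{G,E\}$, let $\operatorname{Hom}_U(H,E)$ be the set of homomorphisms $\rho:H\to E$ with $\rho(U)=U$.

**Proposition 4.3.** *Restriction $\operatorname{Hom}_U(E,E)\to\operatorname{Hom}_U(G,E)$ is a bijection.*

*Proof.* Let $\rho\in\operatorname{Hom}_U(G,E)$. We must show that it has exactly one extension to $E$. We are free to compose $\rho$ with automorphisms of $E$ that preserve $U$.

By Lemma 4.2(c) we may assume $\rho(W)\le W$. Put $\tau=\rho|_W$. By Proposition 3.1(d), after conjugating by an element of $\widehat\Pi$ we may assume that $\theta=\rho|_U$ commutes with $\Pi$ and fixes $Z$ pointwise. Then $(\theta,\tau,\mathrm{id}_{\widehat\Pi})$ defines an automorphism of $E$. Composing with its inverse, we may assume $\rho|_K=\mathrm{id}$.

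Let $H\in\{G,E\}$. Since $C_E(K)=Z$, the homomorphisms $H\to E$ that are the identity on $K$ are exactly the maps $h\mapsto\delta(hK)h$, where $\delta:H/K\to Z$ is a crossed homomorphism. It remains to show that restriction is a bijection from crossed homomorphisms $\Pi\to Z$ to crossed homomorphisms $N\to Z$.

A crossed homomorphism on either group restricts to an $R$-equivariant homomorphism $D\to Z$. This vanishes by (4), because $R_1$ acts trivially on $Z$. A crossed homomorphism on $\Pi/D=R\times\pi$ vanishes on $\pi$, because $\pi$ is perfect and acts trivially. So both sets are identified with the set of crossed homomorphisms $R\to Z$. ∎

## 5. The universal cover is a localisation

Model $BG$ as the regular covering space of $BE$ with group $\pi$. Define
$$X=BG^\wedge,\qquad Y=X_{h\pi}.$$
By (F1), $X$ is simply connected and its homotopy groups are finite 2-groups. So $\pi_1Y=\pi$ and $X\simeq Y\langle1\rangle$, which proves part 1 of the Theorem. The natural map $BE\simeq BG_{h\pi}\to Y$ is a mod 2 homology equivalence.

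For a connected space $S$, covering space theory gives
$$\{\text{maps } S\to Y \text{ trivial on }\pi_1\}\simeq\operatorname{map}(S,X)_{h\pi}. \tag{6}$$
The same holds with $BE$ and $BG$ in place of $Y$ and $X$. By Lemma 2.1,
$$Y\simeq\operatorname{map}(BJ,Y)_0\quad\text{for every finite group }J. \tag{7}$$
So (F3) applies to the target $Y$ whenever the fibre is such a $BJ$.

**Lemma 5.1.** *The map $Y\to\operatorname{map}(B\pi,Y)$ is an equivalence.*

*Proof.* Lemma 2.2 gives $X\simeq\operatorname{map}(B\pi,X)$. By (6), it suffices to show that the homomorphism $\varphi:\pi\to\pi$ induced by any map $h:B\pi\to Y$ is trivial.

By (F1), the map $BE\to BR^\wedge$ extends to a map $r:Y\to BR^\wedge$. The composite $rh$ is null by Lemma 2.2.

Let $P$ be a Sylow 2-subgroup of $\pi$. Put $Q=\varphi(P)$, and let $E_Q$ be the preimage of $Q$ in $E$. The restriction $h|_{BP}$ lifts to the covering space $X_{hQ}$, which is $BE_Q^\wedge$ by (F1). By (F2), the lift is represented by a homomorphism $\rho:P\to E_Q$. Comparing fundamental groups shows that its composite to $Q$ is conjugate to $\varphi|_P$.

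The composite of $\rho$ with $E\to R$ represents $rh|_{BP}$, so it is trivial. By (5), a conjugate of $\varphi|_P$ therefore lifts to a homomorphism $P\to\hat\pi$. Its image lies in $A$ by Lemma 4.1, so $\varphi(P)=1$. The Sylow 2-subgroups generate $\pi$, so $\varphi$ is trivial. ∎

We state the next two lemmas in the generality needed in Section 6.

**Lemma 5.2.** *Let $\widetilde N$ be a 2-perfect central extension of $N$ by a finite 2-group $C$, and let $\widetilde D$ be the preimage of $D$. Every map $B\widetilde N\to X$ is null on $B\widetilde D$.*

*Proof.* By (3), $H^2(R;C)=0$, so $\widetilde N=\widetilde D\rtimes R$. The subgroup $[\widetilde D,R_1]$ is normal in $\widetilde N$. By (4), the quotient by it is the direct product of $R$ and a quotient of $C$. Since $\widetilde N$ is 2-perfect, $[\widetilde D,R_1]=\widetilde D$.

Let $\rho:\widetilde D\langle t\rangle\to G$ represent the restriction of the given map, and put $Q=\rho(\widetilde D)$. By (1), the action of $R$ on $\widetilde D$ descends to $Q$ and is given by a homomorphism
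$$R\longrightarrow N_G(Q)/C_G(Q).$$
It sends $t$ to the class of $\rho(t)$. By Lemma 4.2(d), $\rho(t)$ lies in $O\cap N_G(Q)$, a normal 2-subgroup of $N_G(Q)$. So $R_1$ acts on $Q$ through a 2-group, and hence nilpotently. Since $[Q,R_1]=Q$, we get $Q=1$. ∎

**Lemma 5.3.** *Let $\widetilde U$ be a cover of $U$, and let $\rho:\widetilde U\to G$ represent the restriction of a map $B(\widetilde U\rtimes W)\to X$. Then $\rho(\widetilde U)$ is $1$ or $U$. In the first case the map is null.*

*Proof.* Let $w$ generate $W$. By (1), $\rho c_w=c_x\rho$ for some $x\in G$. The numbers $|W|$ and $|G|/|W|$ are coprime. Replace $x$ by $x^m$, where $m\equiv1 \pmod{|W|}$ and $|G|/|W|$ divides $m$. The equation still holds, and now $x^{|W|}=1$.

By Lemma 4.2(c), after conjugating $\rho$ we may assume $x\in W$. Define $\tau(w)=x$. Since $K$ is normal,
$$\rho(\widetilde U)=[\rho(\widetilde U),\tau(W)]\le K.$$
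This image is a 2-group, so it lies in $U$. Now apply Proposition 3.1(c). The last assertion follows from Lemma 2.1. ∎

**Proof of the Theorem for $n=1$.** All maps from $X$ or $BG$ to $Y$ are trivial on $\pi_1$, by Lemma 4.2(a). So (6) and (F1) give $\operatorname{map}(X,Y)\simeq\operatorname{map}(BG,Y)$. Taking homotopy fixed points for the action of $\pi$ on the sources gives $\operatorname{map}(Y,Y)\simeq\operatorname{map}(BE,Y)$. It therefore suffices to show that
$$\operatorname{map}(BE,Y)\longrightarrow\operatorname{map}(BG,Y)$$
is an equivalence.

Let $H\in\{G,E\}$. The restriction to $BK$ of any map $BH\to Y$ lifts to $X$. By Lemma 5.3,
$$\operatorname{map}(BH,Y)=\mathcal N_H\sqcup\mathcal I_H.$$
Here $\mathcal N_H$ consists of the maps that are null on $BK$. The space $\mathcal I_H$ consists of the maps whose restriction to $BU$ is induced, up to homotopy, by a homomorphism with image $U$. Restriction from $E$ to $G$ respects this decomposition, so we treat the two parts separately.

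*The spaces $\mathcal N_H$.* By (F3),
$$\mathcal N_E\simeq\operatorname{map}(B\Pi,Y),\qquad \mathcal N_G\simeq\operatorname{map}(BN,Y).$$
Every map $BN\to Y$ lifts to $X$, so it is null on $BD$ by Lemma 5.2. The same then holds for every map $B\Pi\to Y$. A second application of (F3) identifies $\mathcal N_E\to\mathcal N_G$ with
$$\operatorname{map}(BR\times B\pi,Y)\longrightarrow\operatorname{map}(BR,Y).$$
This is an equivalence by Lemma 5.1.

*The spaces $\mathcal I_H$.* By Lemma 4.2(b), $C_G(U)$ is a 2-group. So, by (F1) and (F2), the map $\operatorname{map}(BU,BG)\to\operatorname{map}(BU,X)$ restricts to an equivalence between the unions of components given by homomorphisms with image $U$. These unions are $\pi$-invariant. By (6), the same statement holds for
$$\operatorname{map}(BU,BE)\longrightarrow\operatorname{map}(BU,Y).$$

Model $BU$ as a covering space of $BE$. The action of $H/U$ on $BU$ preserves these unions of components. Taking homotopy fixed points identifies $\mathcal I_H$ with the corresponding union of components of $\operatorname{map}(BH,BE)$. Thus, compatibly with restriction,
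$$\mathcal I_H\simeq \operatorname{Hom}_U(H,E)_{hE},$$
where $E$ acts by conjugation. By Proposition 4.3, $\mathcal I_E\to\mathcal I_G$ is an equivalence. ∎

## 6. The higher connected covers

To finish the proof, we show that
$$\operatorname{map}(Y\langle n-1\rangle,Y)\longrightarrow\operatorname{map}(Y\langle n\rangle,Y) \tag{8}$$
is an equivalence for every $n\ge2$. The fibre of $Y\langle n\rangle\to Y\langle n-1\rangle$ is the Eilenberg–Mac Lane space $K(C,n-1)$, where $C=\pi_nY$ is a finite abelian 2-group.

**The case $n\ge3$.** Start from (7) and apply (F3) inductively to $K(C,j-1)\to*\to K(C,j)$. This gives $Y\simeq\operatorname{map}(K(C,j),Y)$ for all $j\ge2$. So (8) is an equivalence by (F3).

**The case $n=2$.** By (F3), it suffices to show that every map $Y\langle2\rangle\to Y$ is null on the fibre $BC$. Every such map lifts to $X$.

Pull back the principal fibration $Y\langle2\rangle\to X$ along $BG\to X$. The result is $B\widetilde G$, for a central extension $\widetilde G$ of $G$ by $C$. By the Serre spectral sequence, $B\widetilde G\to Y\langle2\rangle$ is a mod 2 homology equivalence. Hence $\widetilde G$ is 2-perfect. It now suffices to show that every map $h:B\widetilde G\to X$ is null on $BC$.

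Let $U'$ be the preimage of $U$ in $\widetilde G$. Lift $W$ to $\widetilde G$ by the Schur–Zassenhaus theorem, and put
$$\widetilde U=[U',W],\qquad \widetilde K=\widetilde U\rtimes W.$$
The action is coprime, so $[\widetilde U,W]=\widetilde U$. Thus $\widetilde U$ is a cover of $U$, and $U'=\widetilde UC$. The group $\widetilde K$ is the subgroup generated by the elements of odd order in the preimage of $K$. So $\widetilde K$ and its unique Sylow 2-subgroup $\widetilde U$ are normal in $\widetilde G$.

Let $\rho:U'\to G$ represent $h|_{BU'}$. Lemma 5.3 leaves two cases.

*Suppose that $\rho(\widetilde U)=1$.* Then $h$ is null on $B\widetilde K$. By Lemma 2.1 and (F3), it factors through $B\widetilde N$, where $\widetilde N=\widetilde G/\widetilde K$. This group is a 2-perfect central extension of $N$ by the image of $C$. That image lies in $\widetilde D$, so $h$ is null on $BC$ by Lemma 5.2.

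*Suppose that $\rho(\widetilde U)=U$.* Then $\rho$ induces an automorphism $\alpha$ of the common Frattini quotient $V$. By (1), for each $g\in\widetilde G$ there is $x_g\in G$ with $\rho c_g=c_{x_g}\rho$ on $U'$.

The element $x_g$ acts on $V$ as $\alpha g\alpha^{-1}$. Since $G/U$ acts faithfully on $V$, the elements $x_g$ induce $|G/U|$ distinct automorphisms. They therefore meet every coset of $U$ in $G$.

Because $C$ is central, $\rho(C)$ commutes with every $x_g$ and with $U=\rho(\widetilde U)$. So $\rho(C)$ lies in the centre of $G$, which is trivial by Lemma 4.2(b). Hence $h$ is null on $BC$.

Thus (8) is an equivalence for all $n\ge2$. Together with Section 5, this proves the Theorem. ∎

## 7. Two remaining questions

Our simply connected spaces are infinite complexes, and our argument needs $\pi$ to be perfect. We do not know whether a simply connected *finite* complex can have a localisation that is not simply connected. We also do not know whether a non-perfect finite group can be the fundamental group of a localisation of a simply connected space.
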